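# An area law for the Brownian sphere, via cutting and gluing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the exponential cost for the Brownian sphere to look like a given smooth surface. More precisely, there is a constant $\kappa\in(0,\infty)$ such that, for every Riemannian sphere $X$, the unit-volume Brownian sphere with distances divided by $\rho$ is Gromov–Hausdorff close to $X$ with probability $\exp(-(\kappa+o(1))\operatorname{Area}(X)^2\rho^4)$. If the volume measure is also required to approximate a measure with density $g$, the rate becomes $\kappa\int_X 1/g$.

The proof cuts an atypical Brownian sphere into independent flat cells, and conversely glues copies of a single flat cell into any prescribed surface.

## 1. Introduction

A scaling limit describes what a large random object usually looks like, and large deviations tell how unlikely the other shapes are. For instance, Schilder's theorem attaches to each smooth path its Dirichlet energy. In this work, we find the quantity that plays this role for smooth surfaces in the theory of random plane maps.

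### Random maps and the Brownian sphere

Large uniform quadrangulations, suitably rescaled, converge to the Brownian sphere [LG13, Mi]. This limit is very robust. It is shared by many families of maps, and Brownian limits survive strong conditionings, such as the simplicity of the boundary treated by Bettinelli, Curien, Fredes and Sepúlveda [BCFS]. Although the Brownian sphere is thought of as a uniformly random metric on the sphere, it has Hausdorff dimension $4$ [LG07]. It is thus natural to ask which weight its law gives to the neighborhoods of Riemannian metrics.

### Atypical shapes

Contreras Hip and Gwynne [CG] proved that the Brownian sphere approximates any measured length metric on the sphere with positive probability. Their theorem does not estimate this probability.

In dimension one, a quantitative answer was recently given by Le Gall [LG26]. The Brownian tree resembles a tree $\mathcal T$ at rate $2\operatorname{Length}(\mathcal T)^2$, or $2\int_{\mathcal T}1/g$ if a mass density $g$ is prescribed. His proof transfers Schilder's theorem through the coding by an excursion. This route does not reach surfaces: the large deviations of the Brownian snake [Se] occur at speed $\rho^{4/3}$, whereas we will see that surfaces only appear at speed $\rho^4$.

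Our strategy is closer to that of Basu, Ganguly and Sly [BGS] and of Verges [Ve] in first-passage percolation, where a rate function is obtained by cutting and reassembling atypical environments. Here there is no underlying lattice, so the pieces have to be found in the random geometry itself. As in [BCFS], we cut along boundaries of hulls. We also cut along geodesics, as for the slices of [LG13].

### Setting and notation

Let $\mathbf S$ be the Brownian sphere of unit volume, and let $\rho^{-1}\mathbf S$ be the same measured space with distances divided by $\rho$. A *Riemannian sphere* $X$ is the $2$-sphere with a smooth Riemannian metric. We write $d_X$ for its distance and $A$ for its area measure. If $\mu$ is a probability measure on $X$ whose absolutely continuous part is $g\,dA$, we set
$$\mathcal I(X,\mu)=\int_X\frac{dA}{g}\in(0,\infty].$$
The distances $d_{\rm GH}$ and $d_{\rm GHP}$ are recalled in Appendix A. The Euclidean norm of $\mathbb R^2$ is denoted by $\|\cdot\|$.

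### The area law

**Theorem 1.1.** *There exists $\kappa\in(0,\infty)$ such that, for every Riemannian sphere $X$ and every probability measure $\mu$ on $X$,*
$$\lim_{\delta\to0}\ \limsup_{\rho\to\infty}\ \rho^{-4}\log\mathbb P\big(d_{\rm GHP}(\rho^{-1}\mathbf S,(X,\mu))<\delta\big)=-\kappa\,\mathcal I(X,\mu),$$
*and the same holds with $\liminf$ in place of $\limsup$.*

**Corollary 1.2.** *For every Riemannian sphere $X$,*
$$\lim_{\delta\to0}\ \limsup_{\rho\to\infty}\ \rho^{-4}\log\mathbb P\big(d_{\rm GH}(\rho^{-1}\mathbf S,X)<\delta\big)=-\kappa\,A(X)^2,$$
*and the same holds with $\liminf$. Moreover, for every $\varepsilon>0$ and every small enough $\delta>0$,*
$$\mathbb P\Big(d_{\rm GHP}\big(\rho^{-1}\mathbf S,(X,A/A(X))\big)>\varepsilon\ \Big|\ d_{\rm GH}(\rho^{-1}\mathbf S,X)<\delta\Big)\xrightarrow[\rho\to\infty]{}0 .$$

Curvature thus plays no role: all Riemannian spheres of a given area are equally likely at this order. Furthermore, conditioning on the distances alone makes the Riemannian area measure appear.

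The exponents can be guessed as follows. Tile $\rho X$ with $N$ pieces of diameter $\ell$, each having the typical Brownian volume $\ell^4$. Then $N\ell^2\approx\rho^2A(X)$ and $N\ell^4\approx1$, so that $N\approx\rho^4A(X)^2$, and each piece costs a constant factor.

**Remark 1.3.** By the portmanteau theorem, these results hold, with the same $\kappa$, for every model of random maps that converges to $\mathbf S$ for $d_{\rm GHP}$, the size being sent to infinity first. We do not compute $\kappa$, and we do not identify the rate at non-Riemannian spaces.

In the next section, we define $\kappa$ and derive the above results from three estimates. These are proved in Sections 3, 4 and 5.

## 2. Method of proof

The constant $\kappa$ will be the cost per unit area of a flat rectangle. We first need some vocabulary for paths in the Brownian snake.

### 2.1. Chains and crossings

A *trajectory* $\omega$ is a pair of continuous functions $\zeta,Z$ on $[0,\sigma]$. The function $\zeta$ is positive except at the endpoints, where it vanishes. We write $s\sim t$ if $\zeta_s=\zeta_t=\min_{[s,t]}\zeta$, and require that $Z_s=Z_t$ in this case. The quotient by $\sim$ is a rooted real tree, so we may speak of ancestors of a time. We call $Z_t$ the *label* of $t$ and $\sigma$ the *volume*. A *subtree* is an interval $[a,a']$ with $a\sim a'$, seen as a labeled tree in its own right. We say that $\omega$ is *$u$-descending* if $Z_t\le Z_s+u$ whenever $s$ is an ancestor of $t$.

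Let $\mathbb N$ be the excursion measure of the Brownian snake [LG99], for which $\mathbb N(\sigma\in dv)=(8\pi v^3)^{-1/2}dv$. We freely translate the labels. Multiplying labels by $s$, $\zeta$ by $s^2$ and time by $s^4$ maps $\mathbb N$ to $s^2\mathbb N$.

We use two kinds of *links* between times $u$ and $v$.

- A *tree link* requires $u\sim v$. Its cost is $0$ and its *trace* is $\{u,v\}$.
- An *arc link* is an arc $[u,v]$ of the circle $\mathbb R/\sigma\mathbb Z$. Its cost is $Z_u+Z_v-2\min_{[u,v]}Z$. Its trace consists of the times $p\in[u,v]$ such that $Z_p=\min_{[u,p]}Z$ or $Z_p=\min_{[p,v]}Z$.

An arc link should be seen as a path along which the label falls to its minimum and then rises. It can be split at any time of its trace without changing the total cost.

A *chain* is a finite concatenation of links. Its *range* is the interval of labels on its trace. Its cost is the sum of its total *rise* and its total *fall*, and its *increment* $\Delta$ is their difference. Let $D(s,t)$ be the infimum of the costs of chains from $s$ to $t$. By definition, the Brownian sphere of volume $v$ is the quotient of $([0,\sigma],D,\mathrm{Leb})$ under $\mathbb N(\,\cdot\mid\sigma=v)$. If $Z$ is minimal at $t_*$, then $D(t_*,t)=Z_t-\min Z$.

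The *left side* of an arc $I=[a,a']$ is the set of $p\in I$ with $Z_p=\min_{[a,p]}Z$. The *right side* is defined symmetrically. We write $L(z)$ and $R(z)$ for the first and last times of $I$ with label $z$. Two times on the same side are joined by an arc link whose cost is the difference of their labels.

If an arc link starts in $I$ and leaves it, we can split it on the corresponding side of $I$, at a minimum of $Z$ over the part run before leaving. We perform such splittings without further mention.

A *crossing* of $I$ is a chain from its left side to its right side, all of whose times and arcs lie in $I$. We let $c_I(z,z')$ be the infimum of the costs of crossings from $L(z)$ to $R(z')$, and write $c_\omega$ when $I=[0,\sigma]$. This function is $1$-Lipschitz in each variable. Going through the root shows that $c_\omega(z,z')\le 2Z_0-z-z'$.

A time is *before* $I$ if it is smaller than $a$ or lies on the left side of $I$. Times *after* $I$ are defined symmetrically.

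**Lemma 2.1.** *Let $I$ and $I_1<\dots<I_m$ be subtrees of $\omega$.*

*(i) A chain that leaves $I$ visits a label at most equal to the root label of $I$.*

*(ii) Consider a chain in $[0,\sigma]$ from a time before $I$ to a time after $I$. If its range is strictly above $\min_IZ$, and strictly below the labels of the root of $I$ and of its ancestors, then it contains a crossing of $I$. Hence a crossing of $\omega$ that satisfies this condition for each $I_i$ contains successive crossings of $I_1,\dots,I_m$.*

*(iii) Assume that the labels preceding $I_1$ exceed $z_0$, those between $I_i$ and $I_{i+1}$ exceed $z_i$, and those following $I_m$ exceed $z_m$. Then $c_\omega(z_0,z_m)\le\sum_ic_{I_i}(z_{i-1},z_i)$ whenever the terms are defined.*

*(iv) Assume that the $I_i$ have root label $z$ and lie in an arc whose other labels exceed $z-1$ and whose endpoints have labels above $z$. Then this arc has a crossing with range in $(z-1,z]$ and cost at most $2m+2$.*

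*Proof.* A link leaving $I$ is a tree link at the root of $I$ or an arc containing an endpoint of $I$. This gives (i), which is the cactus bound of [CLM].

The condition in (ii) forbids tree links that enter, leave or straddle $I$, as well as arcs containing $I$. Stop the chain when it is first after $I$, and keep what follows its last visit to a time before $I$. This is a crossing.

In (iii), the time $R(z_i)$ of $I_i$ is linked at no cost to the time $L(z_i)$ of $I_{i+1}$. For (iv), go from $L(z)$ to $R(z)$ using a tree link across each $I_i$ and arc links in between. ∎

### 2.2. Individuals and patterns

Let $\mathcal B$ be the event that some label differs from $Z_0$ by at least $1$. It has finite measure. For $\omega\in\mathcal B$, consider the excursions of the snake beyond the first exit of ancestral lines from $(Z_0-1,Z_0+1)$. Finitely many of them belong to $\mathcal B$, and we call these the *children* of $\omega$. The *body* of $\omega$ is what remains when they are removed, with a record of where they were attached. Labels in the body differ from $Z_0$ by less than $2$.

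The trajectory $\omega$, its children, their children, and so on are called *individuals*. The *label of an individual* is its root label. If $Z_0$ is an integer, the roots of individuals occur along each ancestral line at successive visits to distinct integers.

We use the special Markov property in the form of [LG18, Appendix]. Given the trajectory truncated at the exit, the above excursions form a Poisson process, with intensity the exit local time multiplied by $\mathbb N$. Consequently, given the body, the children are independent with law $\mathbb N(\,\cdot\mid\mathcal B)$, up to translation. The individuals thus form a Galton–Watson tree with i.i.d. bodies.

A *pattern* is a finite plane tree with integer labels, in which the children of each vertex share one label, differing by $1$ from the label of that vertex. Some leaves may be *sockets*, carrying events $E_i\subset\mathcal B$. A trajectory *follows* the pattern if:

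- its tree of individuals begins with the pattern;
- the individual at each socket belongs to the corresponding event;
- every other vertex $v$ has exactly the $d_v$ prescribed children, and a body of volume at most $C_0$.

**Lemma 2.2.** *There are absolute constants $c,C,C_0>0$ such that the following holds.*

*(i) A pattern is followed with $\mathbb N$-measure at least $\prod_v(c^{d_v+1}/d_v!)\prod_i\mathbb N(E_i)$.*

*(ii) The event that $\omega\in\mathcal B$ has at least $m$ individuals and volume at most $V$ has measure at most $Ce^{V-cm}$.*

*Proof.* For large $C_0$, the following has positive measure: the exit local time at $Z_0-1$ is at least $1/C_0$, and both the total exit local time and the volume of the body are at most $C_0$. Given this, there are $d$ children labeled $Z_0-1$ and no others with probability at least $c^{d+1}/d!$. The same holds for $Z_0+1$, and (i) follows by induction.

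Item (ii) is the Chernoff bound for a sum of $m$ i.i.d. positive body volumes. ∎

### 2.3. Flat cells

Given an integer $b\ge10$ and $W>0$, we always set
$$H=b^3W,\qquad e=W/b .$$
A trajectory, translated so that $Z_0=H$, is a *$(b,W)$-cell* if it satisfies the following conditions, in which $[2e,H-2e]$ is called its *core*.

- **(C1)** It is $e$-descending and $|\min Z|\le e$.
- **(C2)** Every crossing with range in the core has cost at least $\|(W,\Delta)\|-e$.
- **(C3)** For $z,z'$ in the core, $c_\omega(z,z')\le\|(W,z-z')\|+e$.

Let $p(b,W,v)$ be the $\mathbb N$-measure of the $(b,W)$-cells of volume at most $vWH$, and define
$$\kappa_b=\liminf_{W\to\infty}\frac{-\log p(b,W,1)}{WH},\qquad\kappa=\sup_b\kappa_b .$$
Scaling gives $p(b,sW,s^2v)=s^{-2}p(b,W,v)$. Hence, for all $v>0$,
$$\liminf_{W\to\infty}\frac{-\log p(b,W,v)}{WH}=\frac{\kappa_b}{v}.\tag{2.1}$$

### 2.4. Proof of Theorem 1.1 provided three estimates

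Let $\mathcal A(r,\delta,\mu)$ be the event that there is a measurable map $f:[0,\sigma]\to X$ with $\delta$-dense image such that
$$\sup_{s,t}\big|r^{-1}D(s,t)-d_X(f(s),f(t))\big|\le\delta\qquad\text{and}\qquad d_{\rm P}\big(r^{-2}f_*\mathrm{Leb},\mu\big)\le\delta .$$

**Proposition 2.3 (Cost of a cell).** *Every $\kappa_b$ is positive, and $\kappa<\infty$.*

**Proposition 2.4 (Gluing).** *If the metric of $X$ is real analytic and $\mu$ has a continuous positive density, then, for every $\delta>0$,*
$$\liminf_{r\to\infty}r^{-2}\log\mathbb N(\mathcal A(r,\delta,\mu))\ge-\kappa\,\mathcal I(X,\mu).$$

**Proposition 2.5 (Cutting).** *For all $X$ and $\mu$,*
$$\lim_{\delta\to0}\limsup_{r\to\infty}r^{-2}\log\mathbb N(\mathcal A(r,\delta,\mu))\le-\kappa\,\mathcal I(X,\mu).$$

*Proof of Theorem 1.1.* Take $r=\rho^2$. Under $\mathbb N(\,\cdot\mid\sigma=ur^2)$, the space $([0,\sigma],r^{-1}D,r^{-2}\mathrm{Leb})$ is distributed as $\rho^{-1}\mathbf S$ with distances multiplied by $u^{1/4}$ and mass by $u$. The event $\mathcal A(r,\delta,\mu)$ forces $|u-1|\le\delta$, and the latter condition has measure of order $\delta/r$. By Appendix A, the probability in the theorem and $\mathbb N(\mathcal A(r,\delta,\mu))$ thus bound each other, up to polynomial factors and to multiplying $\delta$ by a constant.

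This gives the upper bound. It also gives the lower bound under the assumptions of Proposition 2.4.

In general, it suffices to approximate $(X,\mu)$ for $d_{\rm GHP}$ by such pairs without increasing $\mathcal I$ in the limit. Applying the heat semigroup to $\mu$ gives a continuous positive density, and does not increase $\mathcal I$ by Jensen's inequality. We then approximate the metric tensor uniformly by analytic ones. ∎

*Proof of Corollary 1.2.* By the Cauchy–Schwarz inequality, $\mathcal I(X,\mu)\ge A(X)^2$, with equality only for $\mu=A/A(X)$. This choice of $\mu$ gives the lower bound, for every $\delta$.

If $d_{\rm GH}(\rho^{-1}\mathbf S,X)<\delta$, then $\rho^{-1}\mathbf S$ is $O(\delta)$-close for $d_{\rm GHP}$ to $(X,\mu)$ for some probability measure $\mu$. These measures form a compact set, so a finite covering gives the upper bound. Covering only the complement of a neighborhood of $A/A(X)$ gives a strictly larger rate, whence the last claim. ∎

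## 3. Cost of a flat cell

In this section, we prove Proposition 2.3. The letters $c$ and $C$ denote absolute constants that may change from line to line.

### 3.1. Positivity

Consider a cell with integer root label, and an integer $z$ such that $[z-1,z]$ lies in its core. Apply Lemma 2.1(iv) to the $m$ individuals rooted at first visits of ancestral lines to $z$. By (C2), we get $2m+2\ge W-e$. A large cell therefore contains at least $WH/8$ individuals. By Lemma 2.2(ii),
$$p(b,W,v)\le Ce^{(v-c/8)WH}.$$
Taking $v$ small in (2.1) shows that $\kappa_b>0$.

### 3.2. Combs

Consider the pattern formed by a path labeled $T,T-1,\dots,B$. To *graft* a subtree at label $t$ is to insert it as the first child of the vertex labeled $t+1$. A *comb from $T$ to $B$* has grafts $g_1,\dots,g_q$ at labels $T-2\ge t_1>\dots>t_q$ such that $\min_{g_i}Z>t_{i+1}$, where $t_{q+1}=B$. A label of $[B,T]$ is *free* if it lies in none of the intervals $[\min_{g_i}Z,\,t_i-3]$.

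**Lemma 3.1.** *Let $\omega$ be a comb.*

*(i) If $z,z'\in[\min_{g_i}Z,\,t_i-3]$, then $c_\omega(z,z')\le c_{g_i}(z,z')+6$.*

*(ii) If $z$ is free, then $c_\omega(z,z)\le10$.*

*(iii) A crossing with range in $(\min_{g_i}Z,\,t_i)$ contains a crossing of $g_i$.*

*Proof.* For (i), apply Lemma 2.1(iii) to $g_i$ and to the subtree of the path vertex labeled $\lceil z'\rceil+2$, which we cross through its root. For (ii), use only the subtree of the path vertex labeled $\min(\lceil z\rceil+4,T)$. Item (iii) is Lemma 2.1(ii). ∎

### 3.3. Finiteness

We must build cells at a cost that is uniform in $b$. We build walls that are expensive to cross, and pierce them along a few straight lines. Highways of this kind were used in [HM] to prescribe a norm in first-passage percolation.

**Bricks.** For $\mathbb N$-almost every $\omega\in\mathcal B$, we have $c_\omega(z,z')>0$ whenever $\min Z<z,z'<Z_0$. To see this, view $\omega$ as a child of a trajectory having another child with smaller minimum. Every arc link between $L(z)$ and $R(z')$ then has positive cost. There is no tree link between them, because no time is a one-sided local minimum of both $Z$ and $\zeta$ [LGP, Lemma 3.2]. Finally, $D$ vanishes only on pairs joined by a single link of cost zero [LG07, Theorem 3.4].

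By compactness and scaling, there is thus an integer $K\ge4$ for which the following event has positive measure, with $Z_0=0$:
$$-4K\le\min Z\le-3K,\qquad c_\omega\ge1\text{ on }[-2K,-K]^2,\qquad\sigma\le C,\qquad\omega\text{ is $C$-descending}.$$
We call its elements, and their translates, *bricks*.

**Strands.** A *strand from $T$ to $B$* follows a path labeled $T,\dots,B$, where, for each $t\in[B+4K,T-1]$, the vertex labeled $t+1$ has three children: a brick $g_t$, the next vertex of the path, and another brick. Crossing through the path vertex labeled $\min(\lceil z\rceil+4K+2,T)$ shows that $c_\omega(z,z)\le C$ on $[B,T]$.

**Lemma 3.2.** *A crossing of a strand with range in $[B+4K,T-3K]$ has rise and fall both at least $1$.*

*Proof.* By symmetry, it suffices to treat the rise. Suppose that a crossing $\alpha$ starts at label $z_0$ and has rise less than $1$. Once it has spent a cost $\ell$, its label lies in $[z_0-\ell,z_0-\ell+2]$.

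Set $t_0=\lfloor z_0\rfloor+2K$. The starting time precedes the minimum of $g_{t_0}$. For $t\le t_0$, let $\alpha_t$ be $\alpha$ stopped when it is first after $g_t$. We claim that $\alpha_t$ has cost at least $t_0-t$.

Otherwise, take the largest $t$ for which this fails, so that $t<t_0$. The labels on $\alpha_t$ exceed $t-2K$. From the end of $\alpha_{t+1}$ onward, they are at most $t-2K+4\le t-K$. The last link of $\alpha_{t+1}$ cannot jump over $g_{t+1}$, since an arc link would visit too low a label and a tree link too high a label. So $\alpha_{t+1}$ ends on the right side of $g_{t+1}$. By Lemma 2.1(ii), the rest of $\alpha_t$ contains a crossing of $g_t$ with range in $[t-2K,t-K]$. This costs at least $1$, a contradiction.

For $t=B+4K$, the claim shows that $\alpha_t$ ends below the label $B+4K$, which is absurd. ∎

**Fences.** Let $m$ be a large integer. A *slab from $T$ to $B$* is a vertex whose $m$ children are strands from $T-1$ to $B$. Given integers $0=y_0<\dots<y_q=H-3$ with large enough gaps, the *fence with holes* $y_j$ is the comb from $H-1$ to $0$ whose grafts are slabs from $y_j$ to $y_{j-1}+2$. Lemmas 2.1, 3.1 and 3.2 give the following.

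- We have $c_\omega(z,z)\le Cm$ for all $z\in[0,H-1]$, and $c_\omega(y_j,y_j)\le10$.
- A crossing whose range lies in $[0,H-3]$ and stays at distance $C$ from the holes has rise and fall both at least $m$.

A fence contains at most $CmH$ vertices and bricks.

**Gates.** Fix $b$, then $m$ a large multiple of $b$, and let the integer $W$ tend to infinity. Set $n=\lfloor W/m\rfloor$. We consider a root labeled $H$ whose $3n$ children are fences, grouped into $n$ consecutive triples called *walls*.

Draw in the plane the segments from $(0,z)$ to $(nm,z')$, where $z$ and $z'$ run over the multiples of $e/10$ in the core. Their number depends only on $b$, and their slopes are at most $2b^3$ in absolute value. If a segment passes through $((i-1)m,y)$ and $(im,y')$, its *gate* in the $i$-th wall consists of one hole in each of the three fences, at labels
$$y^1=\lfloor y\rfloor,\qquad y^2=\Big\lfloor\tfrac12\big(y+y'+\|(m,y-y')\|\big)\Big\rfloor,\qquad y^3=\lfloor y'\rfloor .$$
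Thus $|y^1-y^2|+|y^2-y^3|$ equals $\|(m,y-y')\|$ up to an absolute constant.

We open this gate only if all the other segments are at vertical distance at least $b^6m$ at abscissa $(i-1)m$. Two segments that come closer than this have slopes differing by at least $1/(20b)$. The number of unopened gates is therefore bounded as $W\to\infty$.

We claim that the result is a cell. Condition (C1) is clear. Passing through the gates of a segment gives, by Lemma 2.1(iii), a crossing whose cost exceeds the length of the segment by at most $Cn+O(1)$. We choose $m$ so large that $Cn\le e/5$. Then (C3) follows from the Lipschitz property.

For (C2), take a crossing of cost $\ell\le2H$ with range in the core, larger costs being harmless. By Lemma 2.1(ii), we can cut it into $n$ portions, the $i$-th of which crosses the three fences of the $i$-th wall. Their costs $\ell_i$ and increments $\Delta_i$ satisfy
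$$\|(m,\Delta_i)\|\le(1+b^{-5})\ell_i+C .$$
Indeed, this is clear if $\ell_i\ge b^5m$. If one of the three fences is crossed away from its holes, then $\ell_i\ge|\Delta_i|+2m$. In the remaining case, the portion successively visits labels within $C$ of three holes. These belong to the same gate because $\ell_i<b^5m$, and the inequality follows from the choice of $y^2$.

Summing over $i$ gives $\|(nm,\Delta)\|\le\ell+2e/5$, whence (C2).

The volume is at most $CWH$. By Lemma 2.2(i), the measure of the construction is at least $\exp(-CWH-O(W\log W))$. By (2.1), $\kappa_b$ is bounded by an absolute constant. This proves Proposition 2.3.

## 4. Gluing cells

In this section, we prove Proposition 2.4. Cells can be put side by side without creating shortcuts, because their sides are geodesics. Stacking two cells does create a shortcut at their joint. We make these harmless by staggering the joints.

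### 4.1. Strips

Let $w$ and $s$ be positive continuous functions on $[a_0,a_1]$, extended by constants. They represent a width and the square root of a volume density. For an interval $Y$, set
$$w^-(Y)=\min_Ys\cdot\min_Y(w/s),\qquad w^+(Y)=\max_Ys\cdot\max_Y(w/s).$$
Both are close to $w(z)$ when $Y$ is a short interval containing $z$.

**Lemma 4.1.** *Let $\varepsilon>0$. For large $r$, and integers $B$ and $T$ within $2$ of $ra_0$ and $ra_1$, the following holds with $Z_0=T$ on an event of measure at least $\exp\big(-(\kappa\int w/s^2+\varepsilon)r^2\big)$.*

- **(S1)** *The trajectory is $\varepsilon r$-descending and $B-2<\min Z\le B$.*
- **(S2)** *The image of $r^{-2}\mathrm{Leb}$ under $Z/r$ is within Prohorov distance $\varepsilon$ of $s^2w\,dz$ on $[a_0,a_1]$.*
- **(S3)** *A crossing with range $rY\subset[B+\varepsilon r,T-\varepsilon r]$ costs at least $(1-\varepsilon)\|(rw^-(Y),\Delta)\|$.*
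- **(S4)** *If $rY\subset[B,T]$ has endpoints $z$ and $z'$, then $c_\omega(z,z')\le(1+\varepsilon)\|(rw^+(Y),z-z')\|$.*

*Proof.* Here $C$ may depend on $w$ and $s$. We choose $b$ large, then $W$ large, and finally let $r\to\infty$.

Since $0<\kappa_b<\infty$, formula (2.1) provides arbitrarily large $W$ for which the $(b,W)$-cells with volume in $[(1-1/b)WH,\,WH]$ have measure at least $\exp(-(\kappa+1/b)WH)$. We use scaled copies of this event.

Set $y_0=T-3$ and
$$y_{k+1}=y_k-\lceil s_k(H+2e)/b\rceil,\qquad\text{where }s_k=s(y_k/r).$$
Then $y_k-y_{k+b}$ lies strictly between $s_k(H+e)$ and $s_k(H+3e)$. Our pattern has a root with $n=\lceil r\max(w/s)/W\rceil$ children, which are combs from $T-1$ to $B$. On the $i$-th comb, we graft at label $y_k$ a cell scaled by $s_k$ whenever
$$k\equiv i\pmod b,\qquad y_{k+b}\ge B,\qquad iW\le r\,(w/s)(y_k/r).$$

Up to a factor close to $1$, the number of cells with label in $r\,dz$ is $r^2w\,dz/(s^2WH)$, and each has volume $s^4WH$. There are at most $Cr^2/W$ other vertices. Lemma 2.2(i) gives the bound on the measure, and (S1) and (S2) hold.

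Any label of a comb that is not in the core of a cell lies within $Ce$ of a free label. By Lemma 3.1 and (C3), every comb thus satisfies
$$c(y,y')\le\|(W\max_Ys,\;y-y')\|+Ce\qquad\text{for }y,y'\in rY.$$
For (S4), we may assume that $z,z'\le T-2$. Interpolate linearly from $z$ to $z'$ across the first $\min(n,\lceil(1+1/b)r\max_Y(w/s)/W\rceil)$ combs. Cross the other combs at the label $z'$, which is free for them. The total error is at most $Cr/b+10n$, which proves (S4).

For (S3), set $m=\lfloor(1-1/b)r\min_Y(w/s)/W\rfloor$ and $W_-=W\min_Ys$. None of the first $m$ combs misses a cell around $rY$. A crossing of cost $\ell$ contains successive crossings of these combs, with costs $\ell_i$ and increments $\Delta_i$. There are three cases.

- If $\ell_i\ge bW$, then $\|(W_-,\Delta_i)\|\le(1+C/b)\ell_i$.
- If the range of the $i$-th crossing lies in the core of a cell, then $\|(W_-,\Delta_i)\|\le\ell_i+Ce$ by Lemma 3.1(iii) and (C2).
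- Otherwise we call $i$ *bad*, and only use $\|(W_-,\Delta_i)\|\le\ell_i+CW$.

A bad crossing starts within $bW+Ce$ of some $y_k$ with $k\equiv i\pmod b$. Between the starts of two bad crossings whose indices differ by less than $b$, the chain therefore spends at least $b^2W/C$. So there are at most $m/b+1+C\ell/(b^2W)$ bad indices. The triangle inequality now gives
$$\|(mW_-,\Delta)\|\le(1+C/b)\ell+Cr/b,$$
and (S3) follows. ∎

### 4.2. Polar coordinates

Fix $x\in X$. For $\theta$ in the circle of unit tangent vectors at $x$, let $E(\theta,z)=\exp_x(z\theta)$, let $\tau(\theta)$ be the cut time, and let $\pi(\theta)=E(\theta,\tau(\theta))$. The map $E$ identifies $\Omega=\{0<z<\tau(\theta)\}$ with an open set of full area, on which the metric reads $dz^2+J^2d\theta^2$. We write $\Omega_\gamma=\{\gamma\le z\le\tau(\theta)-\gamma\}$.

The function $\tau$ is Lipschitz [IT]. For an analytic metric, the cut locus is a point or a finite tree, and every interior point of an edge is reached by exactly two minimizing geodesics [My, Bu]. We call such points *regular*.

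We fix a small $\delta$, then $\varepsilon$ much smaller than $\delta$. Choose a finite set $F\subset\Omega_\delta$ such that each point of $\Omega_\delta$ is joined to $F$ by a path of length at most $\delta$ in $\Omega_{\delta/2}$.

For each pair of points of $F$, choose a path between them whose length exceeds their distance by at most $\delta$, and which consists of finitely many smooth arcs in $\Omega$ and finitely many *bridges*. A bridge goes radially up to a regular cut point and radially down along the other geodesic. Such paths are obtained by perturbing a geodesic so that it avoids $x$ and meets the cut locus at finitely many regular points, and then modifying it near these points.

Next, take $\gamma$ small, so that in particular all these arcs lie in $\Omega_{3\gamma}$. Choose finitely many regular points, including those of the bridges, that cut the cut locus into pieces of diameter at most $\gamma$. Each defines a chord $\{\theta,\theta'\}$ of the circle of directions, and a geodesic loop through $x$.

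The chords do not cross, since two loops on a sphere cannot cross exactly once. The regions delimited by the loops correspond bijectively to the faces of the chord diagram, and to the pieces of the cut locus. We identify a face $P$ with the union of its closed arcs, so that $\pi(P)$ has diameter at most $\gamma$. Pick $x_P\in\pi(P)$ and set $a_P=d_X(x,x_P)+4\gamma$.

For $\theta\in P$, define a $1$-Lipschitz curve $z\mapsto\varphi_P(\theta,z)$ as follows.

- It equals $x$ for $z\le0$, and $E(\theta,z)$ for $0\le z\le\tau(\theta)$.
- It stays at $\pi(\theta)$ for $\tau(\theta)\le z\le\tau(\theta)+\gamma$.
- It then follows the minimizing geodesic to $x_P$ at unit speed, and stops there.

In particular, it equals $x_P$ for $z\ge a_P-\gamma$. On each arc of $P$, the map $\varphi_P$ is $\Lambda$-Lipschitz in $\theta$, for a constant $\Lambda\ge\sup J$ that does not depend on $\gamma$.

Let $w(\theta,z)$ be a positive continuous function bounded by $3\Lambda/\varepsilon$ such that
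$$w=J\text{ on }\Omega_{2\gamma},\qquad w\ge J\text{ on }\Omega,\qquad w=3\Lambda/\varepsilon\text{ outside }\Omega_\gamma .$$
The part of $\bigcup_PP\times[-\gamma,a_P]$ lying outside $\Omega_{2\gamma}$ has Lebesgue measure at most $20\pi\gamma$. We take $\gamma$ so small that the integral of $w$ over this part is at most $\varepsilon$.

### 4.3. Proof of Proposition 2.4

**The pattern.** Subdivide the circle into short arcs $[\theta_{j-1},\theta_j]$ of lengths $\lambda_j$. The subdivision points include the endpoints of the chords and the directions of the points of $F$. To an arc of the face $P$, we attach a *strip* given by Lemma 4.1 on $[-\gamma,a_P]$, with
$$w_j(z)=\lambda_j\,w(\theta_j,z),\qquad s_j(z)^2=g(\varphi_P(\theta_j,z)).$$
The mesh is chosen small after $\gamma$, and the accuracy in Lemma 4.1 after the mesh.

Start from the plane tree dual to the chord diagram, and give the vertex $P$ the label $\lfloor ra_P\rfloor$. Replace the edge dual to a chord $\{\theta,\theta'\}$ by a path whose labels decrease to $\lfloor r(\tau(\theta)+\gamma/2)\rfloor$ and then increase. We call its lowest vertex a *valley*. Finally, insert the strips as sockets in the corners of the vertices $P$, so that the contour meets them in the order of the $\theta_j$, and root the tree at one of the vertices $P$.

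This is a pattern with $O(r)$ vertices. It is followed with measure at least $\exp(-(\kappa\,\mathcal I(X,\mu)+C\varepsilon)r^2)$, where $C$ now depends only on $X$ and $g$. It remains to show that $\mathcal A(r,C\delta,\mu)$ then occurs.

Let $\mathcal T$ be the set of times lying outside the strips or on their sides. We define $\Phi:\mathcal T\to X$ as follows.

- On the left and right sides of the $j$-th strip, $\Phi(t)$ is $\varphi_P(\theta_{j-1},Z_t/r)$ and $\varphi_P(\theta_j,Z_t/r)$ respectively.
- On the body of the vertex $P$, it is $x_P$.
- On the bodies of the path from $P$ to the valley of $\{\theta,\theta'\}$, it is $\varphi_P(\theta,Z_t/r)=\varphi_P(\theta',Z_t/r)$.

These definitions are consistent thanks to the pauses of the curves $\varphi_P$.

**There is no shortcut.** We claim that, for $s,t\in\mathcal T$,
$$d_X(\Phi(s),\Phi(t))\le(1+3\varepsilon)D(s,t)/r.\tag{4.1}$$
After splitting, a chain from $s$ to $t$ is made of links between times of $\mathcal T$, and of subchains inside a strip with both ends on its sides. It suffices to check the inequality for each of these pieces.

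Tree links outside the strips preserve $\Phi$. An arc link between $u,v\in\mathcal T$ that contains the minimum of a strip costs at least $Z_u^++Z_v^+$. This suffices because $d_X(x,\Phi(u))\le Z_u^+/r$.

Any other arc link lies between the minima of two consecutive strips, say the $j$-th and the next. There, $\Phi$ equals $\varphi_P(\theta_j,Z/r)$ up to the valley, if there is one, and $\varphi_{P'}(\theta_j,Z/r)$ afterward, where $P'$ is the next face. These curves are $1$-Lipschitz and coincide up to the label of the valley. So the cost is at least $r\,d_X(\Phi(u),\Phi(v))$. The Lipschitz property also handles subchains with both ends on the same side.

There remains a crossing of the $j$-th strip, from label $rz$ to label $rz'$, with cost $r\ell$. The distance to be bounded is at most $\Lambda\lambda_j+\ell$, so we may assume that $\ell<\Lambda\lambda_j/\varepsilon$. The range is then short, as the mesh is small.

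- If $z$ is within $\gamma/2$ of $-\gamma$ or of $a_P$, both ends have the same image.
- Otherwise (S3) applies. It forces $(\theta_j,z)\in\Omega_\gamma$, since $w=3\Lambda/\varepsilon$ elsewhere. The coordinate segment from $(\theta_{j-1},z)$ to $(\theta_j,z')$ then has length at most $(1+\varepsilon)\|(w_j(z),z-z')\|$, and (S3) concludes.

This proves (4.1).

**There are enough paths.** For $0\le z\le\tau(\theta_j)$, let $m_j(z)$ be the time $R(rz)$ of the $j$-th strip. It is linked at no cost to the time $L(rz)$ of the next strip.

Radial segments can be followed along the sides at exact cost. By (S4), smooth arcs of $\Omega_{3\gamma}$ can be followed across the strips with arbitrarily small relative error. A bridge can be followed through the tree link at the root of its valley, at an extra cost of at most $\gamma r$.

Every time of $\mathcal T$ is within $(\delta+6\gamma)r$ of some $m_j(z)$ with $(\theta_j,z)\in\Omega_\delta$. The choice of $F$ and (4.1) thus give
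$$D(s,t)/r\le d_X(\Phi(s),\Phi(t))+C\delta\qquad\text{for }s,t\in\mathcal T,$$
and $\Phi(\mathcal T)$ is $C\delta$-dense in $X$.

**Every time is close to $\mathcal T$.** Let $t$ belong to the $j$-th strip, with bottom label $B$, and set $u=2r\max w_j$. We may assume that the strip is $u$-descending. If $Z_t\le B+4u$, then $t$ is within $5u$ of the minimum of the strip.

Otherwise, set $z=Z_t-3u$. If $t\notin[L(z),R(z)]$, an arc link of cost $3u$ joins $t$ to a side. If $t\in[L(z),R(z)]$, take by (S4) a crossing from $L(z)$ to $R(z)$ of cost less than $u$. One of its links straddles $t$. It is not a tree link, since $t$ has no ancestor with label below $Z_t-2u$. It is thus an arc $[t_1,t_2]$. The minimum of $Z$ on $[t,t_2]$ is attained on its trace, within distance $4u$ of $t$. In all cases, $t$ is within $5u$ of $\mathcal T$, and $u/r$ is small with the mesh.

Finally, define $f(t)=\varphi_P(\theta_j,Z_t/r)$ on the $j$-th strip, and $f=\Phi$ elsewhere. By the above, $f$ distorts $D/r$ by at most $C\delta$. By (S2) and the choice of $w$, the measure $r^{-2}f_*\mathrm{Leb}$ is within $C\delta$ of $\mu$. ∎

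## 5. Cutting the sphere into cells

In this section, we prove Proposition 2.5. We show that, on $\mathcal A(r,\delta,\mu)$, the trajectory contains many disjoint parts that can be completed into cells at negligible cost.

Fix $b$, $\varepsilon>0$ and disjoint open sets $U_1,\dots,U_q\subset X$. We will prove that, for small $\delta$,
$$\limsup_{r\to\infty}r^{-2}\log\mathbb N(\mathcal A(r,\delta,\mu))\le-\kappa_b\sum_i\frac{(A(U_i)-3\varepsilon)_+^2}{\mu(U_i)+2\varepsilon}.\tag{5.1}$$
This suffices. Indeed, take disjoint compact sets covering most of the area, on each of which $g$ is almost constant and the singular part of $\mu$ vanishes. If the $U_i$ are small neighborhoods of these sets, then $\sum A(U_i)^2/\mu(U_i)$ approaches $\mathcal I(X,\mu)$.

By compactness of $X$, it is enough to prove (5.1) under the additional condition $d_X(f(t_*),x)\le\delta$, where $x$ is fixed and $\delta$ may depend on $x$. We use the polar coordinates of Section 4.2 around $x$. The *height* $z(t)=(Z_t-\min Z)/r$ is then within $2\delta$ of $d_X(x,f(t))$.

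### 5.1. Boxes and blocks

Choose finite unions of closed coordinate rectangles $K_i\subset\Omega$ such that $E(K_i)\subset U_i$ has area at least $A(U_i)-\varepsilon$. Let $H_0$ be small and $W_0=H_0/b^3$. A *box* of $K_i$ at height $h$ is a set $[\theta_1,\theta_2]\times[h-H_0,h]$ with
$$(\theta_1,h)\in K_i,\qquad J(\theta_1,h)(\theta_2-\theta_1)=W_0 .$$
If $H_0$ is small enough, the following holds.

- The enlarged boxes $[\theta_1,\theta_2]\times[h-2H_0,h+3H_0]$ lie in a compact subset of $\Omega\cap E^{-1}(U_i)$.
- For $z,z'\in[h-H_0,h]$, the distance from $E(\theta_1,z)$ to $E(\theta_2,z')$ and the length of the coordinate segment between them are both within $W_0/(2b)$ of $\|(W_0,z-z')\|$.
- Given any arithmetic progression with step close to $H_0$, we can select for each $i$ at least $(A(U_i)-2\varepsilon)/(W_0H_0)$ boxes of $K_i$ with heights in the progression. Selected boxes at the same height have angular intervals separated by a fixed positive gap.

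We fix such an $H_0$, with moreover $2W_0(\operatorname{diam}X+H_0)\le\varepsilon/2$. We set $H=\lfloor rH_0\rfloor$ and $W=H/b^3$, and take $Z_0=0$.

By Lemma 2.2(ii), we may assume that $\omega$ has $O(r^2)$ individuals, since the contrary event has an arbitrarily large rate when the implicit constant is large. There is then a residue class $G$ modulo $H$ such that at most $M=O(r)$ individuals have their label in $G$.

Mark $\omega$, and then, recursively, every individual whose label lies in $G$ and differs from that of its closest marked ancestor. The *block* of a marked individual is what remains of it once its marked descendants are removed. For fixed $G$, the branching property shows that the blocks of the marked individuals other than $\omega$, in depth-first order, are the first terms of an i.i.d. sequence, up to translation.

We select boxes as above, at the heights corresponding to the labels in $G$.

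### 5.2. Locating a box in the trajectory

Consider a selected box, at the height $h$ corresponding to a label $y\in G$. Let
$$\Sigma=E\big([\theta_1,\theta_2]\times[0,h+2H_0]\big).$$
This is a closed disk bounded by two radial sides and a top side. A time is *low* if its height is at most $h+3H_0/2$.

Below, $o(1)$ denotes a quantity that tends to $0$ as $\delta\to0$ and $r\to\infty$, uniformly in $\omega$ and in the box, and *near* means within distance $o(1)$. We use two elementary facts.

First, a path of bounded length from $f(s)$ to $f(t)$ can be *shadowed* by a chain from $s$ to $t$. By this we mean that the trace is mapped near the path and that the cost is at most $r(\text{length}+o(1))$. It suffices to cut the path into pieces of length $\sqrt\delta$ and to join approximate preimages of their endpoints by almost optimal chains.

Second, if $f(s)$ is near $E(\theta,h+2H_0)$, with $\theta\in[\theta_1,\theta_2]$, and if $D(s,p)\le Z_s-Z_p$, then $f(p)$ is near $E(\theta,z(p))$. This follows by compactness from the uniqueness of minimizing geodesics before the cut time.

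Let $\beta$ be a chain shadowing the top side of $\Sigma$, from a time $s_1$ to a time $s_2$.

**Lemma 5.1.** *Apart from at most two boxes at each height, one of the two arcs with endpoints $s_1$ and $s_2$, say $I$, has the following properties.*

*(i) The low times of $I$ are mapped near $\Sigma$, and the sides of $I$ near the corresponding radial sides. The minimal height on $I$ is $o(1)$.*

*(ii) There are disjoint marked individuals $I_1,\dots,I_k\subset I$ with label $y$, all $o(1)r$-descending, such that the other labels in $I$ exceed $y-1$.*

*(iii) The low times that are mapped into $\Sigma$ and not near $\partial\Sigma$ belong to $I$.*

*Moreover, distinct boxes at the same height have disjoint arcs.*

*Proof.* We first define a substitute for the winding number. Close $\beta$ into a chain $\Gamma$ by adding arc links from $s_2$ to $t_*$ and from $t_*$ to $s_1$. Its trace is mapped near $\partial\Sigma$. Let $t$ be a time that is not an endpoint of a link of $\Gamma$. We denote by $i(t)$ the parity of the number of tree links of $\Gamma$ whose interval in $[0,\sigma]$ contains $t$, and by $j(t)$ the parity of the number of arc links of $\Gamma$ containing $t$. Since $\Gamma$ is closed, $i+j$ is constant.

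A link whose trace is at positive $D$-distance from that of $\Gamma$ preserves $i$. For a tree link, this holds because the classes of $\sim$ do not cross. An arc link preserves $j$, because two arcs with interlaced endpoints have a common trace time, namely a minimum of $Z$ on their intersection. By shadowing, $i$ takes a single value $i_{\rm out}$ on the times mapped outside $\Sigma$ and not near it. Similarly, it takes a single value $i_{\rm in}$ on the times mapped into $\Sigma$ and not near $\partial\Sigma$.

The arc links of $\beta$ contain no low time. Hence $j$, and thus $i$, is constant on the low times of each arc between $s_1$ and $s_2$, with different values on the two arcs. Let $I$ be the arc where this value differs from $i_{\rm out}$. Its low times are mapped near $\Sigma$. Its sides follow the radial sides by the second fact above. Its minimum lies on both sides, so it is mapped near $x$. This proves (i).

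Suppose that $I$ contains an endpoint of the arc of another box at the same height. Going from this endpoint toward the minimum of $I$, the first time with label $y$ is a low time of $I$ mapped near the other box. This contradicts (i). By symmetry, the two arcs are disjoint.

Suppose now that $i_{\rm out}=1$. As $i(0)=0$ whenever it is defined, $f(0)$ is near $\Sigma$. If the time $0$ is not low, this can happen for at most one box at height $h$. If it is low, then $0\in I$, which again singles out one box. We discard these boxes, and assume from now on that $i_{\rm out}=0$.

Let $t\in I$ have label at most $y-1$. Since $i(t)=1$, it descends from a time of $\beta$. After this ancestor, its ancestral line visits the label $y+H$ and then the label $y$. So $t$ belongs to a marked individual $I'$ with label $y$ that does not contain this ancestor. By Lemma 2.1(i) applied to $\beta$, the individual $I'$ contains neither $s_1$ nor $s_2$. Hence $I'\subset I$.

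Fix $\eta\in(0,H_0/4)$ and suppose that $I'$ is not $\eta r$-descending. Along some ancestral line of $I'$, take the first time $t'$ whose label exceeds by $\eta r$ that of an ancestor $t''\in I'$. Then $t'$ is low, so $f(t')$ is near $\Sigma$. Shadow a path that goes radially up from $f(t')$ and then follows the top side to $f(s_1)$. This chain leaves the subtree of $t''$ while staying above the label $Z_{t''}$, which contradicts Lemma 2.1(i).

Two individuals obtained in this way cannot be strictly nested, since the line between their roots would rise to $y+H$. This proves (ii).

Finally, Lemma 2.1(iv) provides a crossing of $I$ with range in $(y-1,y]$. By (i), its image goes from one radial side to the other by steps of size $o(1)$, staying near $\Sigma$ at height $h$. Some time of $I$ is thus mapped near $E((\theta_1+\theta_2)/2,h)$. Hence $i_{\rm in}=1$, which gives (iii). ∎

### 5.3. Completing a box into a cell

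We keep the notation of Lemma 5.1. A *completion* $\omega'$ is any trajectory built as follows. Take a root individual labeled $y+1$ with $k$ children labeled $y$. Give these children the blocks of $I_1,\dots,I_k$, in the order of $I$. Replace each of the at most $M$ marked individuals hanging from these blocks by a childless individual. The new bodies are required to have volume at most $C_0$.

**Lemma 5.2.** *For small $\delta$ and large $r$, every completion is a $(b,W)$-cell.*

*Proof.* By Lemma 5.1(ii), the individuals that were replaced have label $y-H$, and their labels stay below $y-H+o(1)r$. There is at least one of them by Lemma 5.1(i). This gives (C1).

It also shows that $I$ and $\omega'$ have the same times with labels in $[y-H+e,\,y-e]$, in the same order, and the same links with range in this interval. Crossings with such a range may thus be read in either of them.

A crossing of $I$ is a chain between times mapped near the two radial sides. The choice of $H_0$ then gives (C2).

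For (C3), shadow the coordinate segment between the radial sides by a chain from the time $L(z)$ of $I$ to its time $R(z')$. This chain has cost at most $\|(W,z-z')\|+e$ and range in $[y-H+e,\,y-e]$, but it might leave $I$. By Lemma 5.1(iii), a time of the chain mapped near the middle of the segment belongs to $I$. From this time, follow the chain in each direction until it first meets a side of $I$. It stays in $I$ meanwhile, since tree links at these labels do not leave the $I_i$. By Lemma 5.1(i), the first half can only meet the left side, and the second half the right side.

We finish by moving along the sides to $L(z)$ and $R(z')$. This costs no more than the parts of the chain that were removed. ∎

### 5.4. Proof of Proposition 2.5

Call a tuple of at most $M$ blocks *$v$-admissible* if its total volume is at most $vr^2$, at most $M$ marked individuals hang from it, and all its completions are cells. As in Lemma 2.2(i), completing a tuple costs a factor $e^{-O(r\log r)}$ and adds a volume $O(r)$. By (2.1), a tuple of independent blocks is therefore $v$-admissible with probability at most
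$$\exp\Big(-\frac{\kappa_b(W_0H_0)^2}{v}\,r^2+o(r^2)\Big)\qquad\text{as }r\to\infty .$$

By Lemmas 5.1 and 5.2, we obtain for each $i$ a number $n_i\ge(A(U_i)-3\varepsilon)/(W_0H_0)$ of admissible tuples, and no block is used twice. The blocks of a tuple are mapped near its box. So the total volume of the tuples coming from $K_i$ is at most $(\mu(U_i)+\delta)r^2$.

The total number of boxes is bounded by a constant $N$. Round the volume of each tuple up to a positive multiple $v_{i,l}\,r^2$ of $\varepsilon r^2/N$. For $\delta\le\varepsilon$, we have $\sum_lv_{i,l}\le\mu(U_i)+2\varepsilon$.

There are $e^{O(r\log r)}$ ways of choosing $G$, the numbers $v_{i,l}$, and the disjoint tuples among the first $M$ blocks. For each choice, the tuples are independent. By the Cauchy–Schwarz inequality,
$$\sum_{l=1}^{n_i}\frac{(W_0H_0)^2}{v_{i,l}}\ge\frac{(n_iW_0H_0)^2}{\mu(U_i)+2\varepsilon}.$$
A union bound yields (5.1). ∎

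## Appendix A. Gromov–Hausdorff–Prohorov topology

The Prohorov distance $d_{\rm P}(\mu,\nu)$ between finite measures is the infimum of the $\delta>0$ such that $\mu(F)\le\nu(F^\delta)+\delta$ and $\nu(F)\le\mu(F^\delta)+\delta$ for all closed sets $F$, where $F^\delta$ is the $\delta$-neighborhood of $F$. Given two compact measured metric spaces, consider their isometric embeddings into a common space. The infimum of the Hausdorff distance between the images is $d_{\rm GH}$. The infimum of the maximum of this distance and of the Prohorov distance between the measures is $d_{\rm GHP}$.

We used the following standard comparisons, in which $C$ is an absolute constant; see [BBI, Section 7.3] for the metric part. If $d_{\rm GH}<\delta$, there is a measurable map from the first space to the second with distortion at most $C\delta$ and $C\delta$-dense image. If $d_{\rm GHP}<\delta$, this map can be chosen to push the first measure to within Prohorov distance $C\delta$ of the second. Conversely, a map with these three errors at most $\delta$ gives $d_{\rm GHP}\le C\delta$.
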